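\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\findemo}{\hfill $\square$\par\vspace{0.3cm}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cs}{{\mathcal S}}
\newcommand{\gh}{{\mathfrak g}}
\newcommand{\sm}{{\mathsf m}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The critical Ising model and the equation $\Delta u=u^3$]{Capacity estimates for the critical Ising model above four dimensions and the equation $\Delta u=u^3$}
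\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constants depending only on the dimension, the magnetization of the critical nearest-neighbour Ising model on $\Z^d$, $d\geq 5$, in an arbitrary nonnegative external field $h$. At every site it is comparable to the solution of the Landau equation $-\Delta u+u^3=h\wedge 1$, and to a capacity defined by a cubic energy. In particular, the magnetization created by plus spins on an arbitrary set is given by a Wiener series. For the lattice approximations of a compact set $K\subset\R^d$, the rescaled magnetization is comparable in the limit to the maximal solution of $\Delta u=u^3$ outside $K$. We also compute its decay away from a flat defect of any dimension. A logarithmic correction appears in codimension three.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that, as far as two-sided estimates are concerned, the critical Ising model in dimension $d\geq 5$ is related to the equation $\Delta u=u^3$ as super-Brownian motion is related to $\Delta u=u^2$. Recall that hitting probabilities of super-Brownian motion solve a quadratic equation and are governed by capacities. Dynkin \cite{Dy} identified the polar sets, Dhersin and Le~Gall \cite{DLG} found the Wiener test, and Delmas and Dhersin \cite{DD} proved that the hitting measure of any space-time set is comparable to a single capacity, attached to the starting point. The analytic side of the elliptic theory is known for every power $u^q$, $q>1$ (see \cite{BP,La,MV}). Its superprocess side stops at $q=2$, because $u^q$ is not a branching mechanism for $q>2$.

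We fix $d\geq 5$. Let $|\cdot|$ be the supremum norm on $\Z^d$, and set $g(x)=(1+|x|)^{2-d}$. A \emph{field} is any function $h:\Z^d\to[0,\infty]$. A \emph{measure} on $\Z^d$ will always be finite and finitely supported. We write $|\mu|$ for its mass and $(\mu,g)=\sum_x\mu(x)g(x)$. The capacity of a field is
\[
\capa(h)=\sup\big\{(\mu,g);\ 0\leq\mu\leq h,\ I(\mu)\leq(\mu,g)\big\},
\quad\text{where}\quad
I(\mu)=\sum_y g(y)\,\big(g*\mu(y)\big)^3 .
\]
We identify a set $A\subset\Z^d$ with the field equal to $\infty$ on $A$ and to $0$ elsewhere. Then
\[
\capa(A)=\bigg[\inf_\nu\ \sum_y g(y)\Big(\sum_x\nu(x)\frac{g(x-y)}{g(x)}\Big)^3\bigg]^{-1/2},
\]
where $\nu$ runs over the probability measures on $A$. This is the capacity of \cite{DD}, with a Green kernel in place of the heat kernel and a cube in place of the square.

Let us now define the model. Given couplings $J_{uv}\geq 0$ on the nearest-neighbour edges, a finite-valued field $h$ and a finite set $\Lambda$, a configuration $\sigma\in\{-1,1\}^\Lambda$ has probability proportional to
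\[
\exp\Big(\sum_{\{u,v\}\subset\Lambda}J_{uv}\sigma_u\sigma_v+\sum_{u\in\Lambda}h(u)\sigma_u\Big).
\]
By Griffiths' inequalities, expectations of products of spins are nonnegative and nondecreasing in $\Lambda$, $J$ and $h$. Increasing limits therefore define a state $\av{\cdot}_{J,h}$ on $\Z^d$ for every field. We set $m_{J,h}(x)=\av{\sigma_x}_{J,h}$. We omit $J$ when it is identically equal to the critical value $\beta_c$. Thus $m_A(x)$ is the critical magnetization at $x$ when the spins of $A$ are fixed to $+1$. It is also a hitting probability: that of $A$ by the cluster of $x$, in the FK representation with $A$ wired.

Landau theory predicts that $m_h$ behaves like the solution of a cubic equation. Let $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$, and let $u_h$ be the unique bounded solution of
\begin{equation}\label{eq:landau}
-\Delta u+u^3=h\wedge 1\quad\text{on }\Z^d .
\end{equation}
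Our main result confirms the prediction, uniformly over all fields.

\begin{theorem}\label{th:main}
There are positive constants $c$ and $C$, depending only on $d\geq5$, such that for every field $h:\Z^d\to[0,\infty]$,
\[
c\,\capa(h)\leq m_h(0)\leq C\,\capa(h),
\]
and for every $x\in\Z^d$,
\[
c\,u_h(x)\leq m_h(x)\leq C\,u_h(x).
\]
\end{theorem}

Three special cases were known, and they enter the proof. For a small constant field, $m_h$ is of order $h^{1/3}$, by Aizenman and Fern\'andez \cite{AF}. For a single plus spin, the statement is the estimate of the critical two-point function, completed by Duminil-Copin and Panis \cite{DCP}. For plus spins outside a box of size $n$, the magnetization at the centre is of order $1/n$, by van Engelenburg, Garban, Panis and Severo \cite{EGPS} (see also \cite{HHS}).

For arbitrary sets, the closest results we know concern other graphs or other models. Pemantle and Peres \cite{PP} showed that the Ising model on a tree with plus boundary condition is governed by an $L^3$ capacity. Their proof rests on an exact recursion, which has no counterpart on $\Z^d$. For high-dimensional percolation, where the relevant equation is again quadratic, the comparison of hitting probabilities with a capacity was conjectured by Asselah, Schapira and Sousi \cite{ASS} and proved by Schapira \cite{Sc}.

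The difficult part of Theorem \ref{th:main} is the upper bound. The magnetization satisfies no closed equation, so the test function method of \cite{DD} is not available. We use instead a \emph{screening inequality}, which quantifies the strict subadditivity of $h\mapsto m_h$. In section 2 we show that such an inequality produces a measure of small energy. In section 3 we prove it for the Ising model. Section 4 contains the lower bound and the comparison with $u_h$. The random current identities we need are proved in the appendix.

For plus boundary conditions, Theorem \ref{th:main} takes the form of a Wiener series. For a finite set $A$, let
\[
\Capa(A)=\Big[\inf_\nu\|g*\nu\|_3^3\Big]^{-1/2},
\]
where $\nu$ runs over the probability measures on $A$. This is the lattice version of the Bessel capacity $C_{2,3/2}$.

\begin{corollary}\label{cor:wiener}
Let $A\subset\Z^d$ and $A_n=\{x\in A;\ 2^n\leq 1+|x|<2^{n+1}\}$. Then, with constants depending only on $d$,
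\[
m_A(0)\asymp\capa(A)\asymp\sum_{n\geq0}2^{-n(d-2)}\Capa(A_n).
\]
\end{corollary}

We deduce a link with the continuous equation. For a compact set $K\subset\R^d$, let $U_K$ be the maximal nonnegative solution of $\Delta U=U^3$ in $\R^d\setminus K$. Let $K_N$ be the set of lattice points at distance at most $1$ from $NK$.

\begin{corollary}\label{cor:pde}
There are positive constants $c$ and $C$, depending only on $d$, such that for every compact set $K\subset\R^d\setminus\{0\}$,
\[
c\,U_K(0)\leq\liminf_{N\to\infty}N\,m_{K_N}(0)\leq\limsup_{N\to\infty}N\,m_{K_N}(0)\leq C\,U_K(0).
\]
Moreover $N\,m_{K_N}(0)\to0$ if and only if $C_{2,3/2}(K)=0$.
\end{corollary}

By the theorem of Baras and Pierre \cite{BP}, the last condition means that $K$ is removable for $\Delta U=U^3$. This is the analogue for $q=3$ of Dynkin's description of polar sets.

Both corollaries are proved in section 5, where we also treat flat defects. All our estimates hold up to constants: we do not prove that $N\,m_{K_N}(0)$ converges in general. We do not treat $d=4$ or fields of variable sign.

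We write $B_\ell=\{x\in\Z^d;\ |x|\leq\ell\}$ and
\[
\alpha=d-3 .
\]
Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $d$ and may change from line to line. We write $a\asymp b$ for $cb\leq a\leq Cb$.

\section{Comparison of a subadditive set function with the capacity}

This section does not involve the Ising model. We prove a criterion which will be applied to both $m_h$ and $u_h$.

\begin{proposition}\label{prop:crit}
Let $f:\Z^d\to[0,1]$. Let $\sm$ be a nondecreasing subadditive function on the finite subsets of $\Z^d$, with $\sm(\emptyset)=0$. Let $C_0\geq1$, and assume that $\sm(\{x\})\leq C_0f(x)g(x)$ for all $x$. Assume also that whenever $\ell\geq1$ is an integer, $|x|\geq C_0\ell$, and $A,A'$ are disjoint subsets of $x+B_\ell$, the function $F=\sm/g(x)$ satisfies:
\begin{itemize}
\item[(a)] $F(A)\leq C_0\ell^\alpha$;
\item[(b)] if $F(A')\geq C_0\ell^{(d-2)/2}$ and $F(A')\geq C_0F(A)$, then
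\[
F(A\cup A')\leq F(A')+\Big(1-\frac{F(A')^2}{C_0\ell^{2\alpha}}\Big)F(A).
\]
\end{itemize}
Then $\sup_A\sm(A)\leq C\capa(f)$, where $C$ depends only on $C_0$ and $d$.
\end{proposition}

Condition (b) is the screening inequality. We need two lemmas on energies. For an integer $b\geq2$, a \emph{cube} is a set $Q=b^ny+\{0,\dots,b^n-1\}^d$ with $y\in\Z^d$ and $n\geq0$. Its side is $\ell_Q=b^n$. The first lemma is a case of Wolff's inequality (see \cite{AH}), which has a short proof for the exponent $3$.

\begin{lemma}\label{lem:wolff}
For every measure $\mu$, we have $\|g*\mu\|_3^3\asymp\sum_Q\mu(Q)^3\ell_Q^{-2\alpha}$, with constants depending on $b$ and $d$.
\end{lemma}

\noindent\textbf{Proof.}
We have $g*\mu\geq c\sum_Q\ell_Q^{2-d}\mu(Q)\ind_Q$, which gives the lower bound. Conversely, $g\leq C\sum_\ell\ell^{2-d}\ind_{B_\ell}$, where $\ell$ runs over the powers of $b$. Set $a_\ell(x)=\ell^{-\alpha}\mu(x+B_{2\ell})$. Expanding the cube, we get
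\begin{align*}
\|g*\mu\|_3^3
&\leq C\sum_{\ell_1\leq\ell_2\leq\ell_3}(\ell_1\ell_2\ell_3)^{2-d}\,\ell_1^d\sum_x\mu(x)\,\mu(x+B_{2\ell_2})\,\mu(x+B_{2\ell_3})\\
&\leq C\sum_x\mu(x)\sum_{\ell_2\leq\ell_3}\frac{\ell_2}{\ell_3}\,a_{\ell_2}(x)a_{\ell_3}(x)
\leq C\sum_\ell\sum_x\mu(x)\,a_\ell(x)^2 .
\end{align*}
Finally, $\sum_x\mu(x)\mu(x+B_{2\ell})^2\leq C\sum_{\ell_Q=\ell}\mu(Q)^3$.
\findemo

\begin{lemma}\label{lem:sum}
Let $M\geq1$, and let $(\mu_j,\ell_j)$ be a finite family with $\ell_j\geq 1$. Assume that $\mu_j$ is carried by $\{\ell_j\leq1+|x|\leq M\ell_j\}$, that $\|g*\mu_j\|_3^3\leq M|\mu_j|$, and that each interval $[t,2t]$ contains $\ell_j$ for at most $M$ indices $j$. Then $\mu=\sum_j\mu_j$ satisfies $I(\mu)\leq C(\mu,g)$, where $C$ depends only on $M$ and $d$.
\end{lemma}

\noindent\textbf{Proof.}
Set $v_j=g*\mu_j$ and $a_j=\ell_j^{2-d}|\mu_j|\asymp(\mu_j,g)$. Since $\|v_j\|_3^3\geq c|\mu_j|^3\ell_j^{-2\alpha}$, we have $a_j\leq C/\ell_j$. Let $\omega_j(y)$ be the larger of $\ell_j/(1+|y|)$ and its inverse. Then $\sum_j\omega_j^{-1/2}\leq C$, and H\"older's inequality gives
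\[
I(\mu)\leq C\sum_j\sum_yg(y)\,\omega_j(y)\,v_j(y)^3 .
\]
If $1+|y|\geq\ell_j/2$, then $g(y)\omega_j(y)\leq C\ell_j^{2-d}$, so these sites contribute at most $Ca_j$. At the other sites $v_j\leq Ca_j$, and the sum of $g\omega_j$ over them is at most $C\ell_j^2$. They contribute at most $C\ell_j^2a_j^3\leq Ca_j$.
\findemo

\noindent\textbf{Proof} of Proposition \ref{prop:crit}.
We construct a flow on a tree of cubes, in the spirit of \cite{Ly,PP}. Constants may depend on $C_0$, and $b$ will be chosen in terms of $C_0$ and $d$.

Call a cube admissible if it is a singleton, or if its distance to $0$ is at least $C_0$ times its side. The maximal admissible cubes form a partition of $\Z^d$. On such a cube $P$ we have $\ell_P\leq1+|x|\leq Cb\,\ell_P$. Hence there is a bounded number of them of each side.

Fix $P$ and $x_P\in P$, and set $F=\sm/g(x_P)$. The function $g$ varies on $P$ by a factor at most $2^{d-2}$. Hence (a) and (b) hold for this $F$ in every cube $Q\subset P$ of side $\ell>1$, with a larger constant $C_1$ which does not depend on $b$.

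For such a cube $Q$, let $Q_1,\dots,Q_{b^d}$ be its subcubes of side $\ell/b$, and set $F^+(Q)=\sum_iF(Q_i)\geq F(Q)$. Define $\theta_P=1$ and, with the convention $0/0=1$,
\[
\theta_{Q_i}=\theta'_Q:=\theta_Q\,F(Q)/F^+(Q).
\]
Let $\mu_P(x)=\theta_{\{x\}}F(\{x\})$ for $x\in P$. Then $\mu_P\leq Cf$. By induction on the side, $\mu_P(Q)=\theta_QF(Q)$ for every cube $Q\subset P$. Set
\[
e(Q)=\mu_P(Q)^3\ell_Q^{-2\alpha}=\mu_P(Q)\,\theta_Q^2\,F(Q)^2\ell_Q^{-2\alpha}.
\]
We claim that, if $\ell=\ell_Q>1$,
\begin{equation}\label{eq:rec}
e(Q)\leq C\mu_P(Q)\big(\theta_Q-\theta'_Q+\ell^{4-d}\big)+(8C_1)^3b^{-2\alpha}\sum_ie(Q_i).
\end{equation}
There are four cases.

1) If $F(Q)\leq4C_1\ell^{(d-2)/2}$, then $e(Q)\leq C\ell^{4-d}\mu_P(Q)$. We exclude this case from now on.

2) If $F^+(Q)\geq2F(Q)$, then $\theta_Q-\theta_Q'\geq\theta_Q/2$, and \eqref{eq:rec} follows from (a).

3) If $F^+(Q)<2F(Q)$ and $F(Q_i)\geq F(Q)/(4C_1)$ for some $i$, then $\mu_P(Q)\leq8C_1\mu_P(Q_i)$. Thus $e(Q)$ is bounded by the last term of \eqref{eq:rec}.

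4) In the remaining case, let $V_j=Q_1\cup\dots\cup Q_j$, and let $k$ be the first index with $F(V_k)\geq F(Q)/4$. By subadditivity, $F(V_k)\leq F(Q)/2$, and so $\sum_{j>k}F(Q_j)\geq F(Q)/2$. For $j>k$ we may apply (b) to $A=Q_j$ and $A'=V_{j-1}$. With $\gamma=F(Q)^2/(16C_1\ell^{2\alpha})$, this gives
\[
F(V_j)\leq F(V_{j-1})+(1-\gamma)F(Q_j).
\]
Summing over $j$, we get $F(Q)\leq F^+(Q)-\gamma F(Q)/2$. As $F^+(Q)<2F(Q)$, it follows that $\theta_Q-\theta'_Q\geq\gamma\theta_Q/4$. This proves \eqref{eq:rec}.

Choose $b$ such that $(8C_1)^3b^{-2\alpha}\leq1/2$, and sum \eqref{eq:rec} over $Q\subset P$. Along the cubes containing a given site, the differences $\theta_Q-\theta'_Q$ add up to at most $1$, and $\sum\ell^{4-d}$ is bounded. For singletons, $e(\{x\})\leq C\mu_P(x)$. Thus $\sum_{Q\subset P}e(Q)\leq C|\mu_P|$. In Lemma \ref{lem:wolff}, the cubes containing $P$ contribute at most $Ce(P)$. We obtain
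\[
\|g*\mu_P\|_3^3\leq C|\mu_P|,\qquad (\mu_P,g)\asymp g(x_P)F(P)=\sm(P).
\]
Given a finite set $A$, let $\mu$ be the sum of the $\mu_P$ over the cubes $P$ meeting $A$. Then $\mu\leq Cf$ and $\sm(A)\leq C(\mu,g)$. Lemma \ref{lem:sum} gives $I(\mu)\leq C(\mu,g)$. So a fixed small multiple of $\mu$ satisfies the constraints in the definition of $\capa(f)$.
\findemo

\section{Upper bound for the magnetization}

We now check the assumptions of Proposition \ref{prop:crit} for the Ising model. All couplings satisfy $0\leq J\leq\beta_c$. This includes finite volumes, by taking $J=0$ on the edges not contained in $\Lambda$. We write $\av{X;Y}$ for a covariance, and
\[
G_J(x,y)=\av{\sigma_x\sigma_y}_{J,0}=m_{J,\{y\}}(x),\qquad T_{J,h}(x,y)=\av{\sigma_x;\sigma_y}_{J,h}.
\]
We denote by $G^S_J(x,y)$ the two-point function after the sites of $S$ have been deleted. It is $0$ if $x$ or $y$ belongs to $S$.

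We use three known results on the model in dimension $d\geq5$.
\begin{itemize}
\item[(K1)] At $\beta_c$, $G(x,y)\asymp g(x-y)$.
\item[(K2)] For $\beta_c/2\leq\beta<\beta_c$, there is a set $S$ with $0\in S\subset B_{C(\beta_c-\beta)^{-1/2}}$ such that
\[
\varphi_\beta(S):=\beta\sum_{u\in S,\ v\notin S,\ u\sim v}G_\beta^{S^c}(0,u)\leq1/2 .
\]
\item[(K3)] For a constant field $\eta>0$, $m_\eta(0)\leq C\eta^{1/3}$.
\end{itemize}
The upper bound in (K1) is the pointwise form of the infrared bound \cite{FSS} (see \cite{ADC}). Duminil-Copin and Panis \cite{DCP} proved that $G_\beta(0,x)\geq cg(x)$ for $\beta_c/2\leq\beta\leq\beta_c$ and $|x|\leq cL(\beta)$. Here $L(\beta)$ is, up to a constant factor, the least diameter of a set $S\ni 0$ with $\varphi_\beta(S)<1/2$, and $L(\beta_c)=\infty$. This gives the lower bound in (K1). It also gives (K2), because $\sum_xG_\beta(0,x)\leq C/(\beta_c-\beta)$ by \cite{Ai}. The bound (K3) is proved in \cite{AF}.

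We also use three classical inequalities. The GHS inequality \cite{GHS} says that $T_{J,h}$ is nonincreasing in $h$. Equivalently, in any state $\av{\cdot}_{J,h}$,
\begin{equation}\label{eq:ghs}
\av{\sigma_z;\sigma_u\sigma_v}\leq T(z,u)m(v)+T(z,v)m(u).
\end{equation}
For finite fields with finite support, we have
\begin{equation}\label{eq:int}
m_{J,h+h'}(z)-m_{J,h'}(z)=\int_0^1\sum_xh(x)\,T_{J,th+h'}(x,z)\,dt .
\end{equation}
Hence $m_{J,h}$ is subadditive in $h$, and $m_{J,h}\leq Cg*h$ since $T_{J,h}\leq G_J\leq Cg$. Integrating \eqref{eq:ghs} in the couplings gives, for $J'\leq J$,
\begin{equation}\label{eq:lower}
m_{J,h}(z)-m_{J',h}(z)\leq C\sum_u\sum_{v\sim u}(J_{uv}-J'_{uv})\,g(z-u)\,m_{J,h}(v).
\end{equation}
The Simon--Lieb inequality (see \cite{Li,DCT}, the field being represented by an extra vertex) says that, if $S$ is finite, $x\in S$ and $h=0$ on $S$, then
\begin{equation}\label{eq:sl}
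m_{J,h}(x)\leq\sum_{u\in S,\ v\notin S,\ u\sim v}G_J^{S^c}(x,u)\,J_{uv}\,m_{J,h}(v).
\end{equation}
Finally, Lebowitz's inequality \cite{Le} says that, if $X$ and $Y$ are products of spins, then
\begin{equation}\label{eq:leb}
\av{XY}_{J,h+h'}-\av{XY}_{J,h}\geq\big|\av{X}_{J,h+h'}\av{Y}_{J,h}-\av{X}_{J,h}\av{Y}_{J,h+h'}\big| .
\end{equation}

\begin{lemma}\label{lem:decay}
There are constants $\kappa$ and $\rho_0\geq2$, with $\kappa\rho_0^{-2}\leq\beta_c/2$, such that the following holds. For every $\rho\geq\rho_0$ there is a measure $k_\rho$ on $B_{\rho/2}$, of mass at most $1/8$, such that
\[
m_{J,h}(x)\leq\sum_yk_\rho(y)\,m_{J,h}(x+y)
\]
whenever $h=0$ and $J\leq\beta_c-\kappa\rho^{-2}$ in $x+B_{\rho/2}$.
\end{lemma}

\noindent\textbf{Proof.}
Apply (K2) with $\beta=\beta_c-\kappa\rho^{-2}$. If $\kappa$ and then $\rho_0$ are large enough, the set $S$ and its neighbours lie in $B_{\rho/6}$. Iterate \eqref{eq:sl} three times, with translates of $S$.
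\findemo

The next lemma bounds the effect of cutting the lattice along the boundary of a box. For an integer $r\geq1$, let
\[
W_r=\{y\in\Z^d;\ r\leq|y|\leq3r\}.
\]

\begin{lemma}\label{lem:cut}
Assume that $h=0$ on $W_r$. Let $J^\circ$ be obtained from $J$ by setting to zero the couplings between $B_{2r}$ and its complement. Then, for $|z|\geq4r$,
\[
m_{J,h}(z)-m_{J^\circ,h}(z)\leq C\,g(z)\,r^{-2}\sum_{w\in W_r}m_{J,h}(w).
\]
\end{lemma}

\noindent\textbf{Proof.}
We lower the couplings in thinner and thinner shells. Let $r_k=2^{-k}r$ and $H_k=\{y;\ \big||y|-2r\big|\leq r_k\}$, so that $H_0=W_r$. Let $n\geq0$ be the first index with $r_n<\rho_0$. Note that $r_n\geq1$. Set $J^0=J$. For $k<n$, define $J^{k+1}$ as $J^k\wedge(\beta_c-\kappa r_k^{-2})$ on the edges contained in $H_k$, and as $J^k$ elsewhere. Write $m_k=m_{J^k,h}$ and $s_k=\sum_{H_k}m_k$.

For $x\in H_{k+1}$ we have $x+B_{r_k/2}\subset H_k$. Summing Lemma \ref{lem:decay} over these $x$, we get $s_{k+1}\leq\frac18\sum_{H_k}m_{k+1}\leq s_k/8$. Since $g(z-u)\leq Cg(z)$ on $W_r$, inequality \eqref{eq:lower} gives
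\[
m_k(z)-m_{k+1}(z)\leq Cg(z)\,r_k^{-2}s_k\leq C\,2^{-k}g(z)\,r^{-2}s_0 .
\]
Finally, set to zero in $J^n$ the couplings between $B_{2r}$ and its complement. These edges lie in $H_n$, so $m_n(z)$ decreases by at most $Cg(z)8^{-n}s_0\leq Cg(z)r^{-2}s_0$. The resulting couplings are at most $J^\circ$, and the lemma follows.
\findemo

We draw two consequences. First, \eqref{eq:lower} with a plus spin at $v$ shows that, for any set $S$,
\begin{equation}\label{eq:del}
G_J(u,v)-G^S_J(u,v)\leq C\sum_{y\in S}g(u-y)g(y-v).
\end{equation}
If $|u|,|v|\geq4r$, we can delete $B_{2r}$ by Lemma \ref{lem:cut} and then delete the rest of $S$ by \eqref{eq:del}. This gives
\begin{equation}\label{eq:del2}
G_J(u,v)-G_J^S(u,v)\leq Cr^{d-2}g(u)g(v)+C\sum_{y\in S,\ |y|>2r}g(u-y)g(y-v).
\end{equation}
Second, if $h$ is carried by $B_{r-1}$ and $|z|\geq4r$, then $m_{J^\circ,h}(z)=0$, so that
\begin{equation}\label{eq:out}
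m_h(z)\leq C\,g(z)\,r^{-2}\sum_{w\in W_r}m_h(w).
\end{equation}

We next prove condition (a). The first assertion below is the one-arm bound of \cite{EGPS}, to which we also credit the idea of trading coupling strength for field. We include a short proof.

\begin{lemma}\label{lem:ball}
If $h=0$ on $B_n$, with $n\geq1$, then $m_h(0)\leq C/n$. If $h$ is carried by $B_\ell$, with $\ell\geq1$, then
\begin{equation}\label{eq:ball}
m_h(z)\leq C\ell^\alpha g(z)\quad\text{for }|z|\geq8\ell .
\end{equation}
\end{lemma}

\noindent\textbf{Proof.}
Let $a_n$ be the supremum of $m_h(0)$ over the fields vanishing on $B_n$. It is nonincreasing and at most $1$. So it is enough to show, for a large constant $\lambda$, that $a_n\leq\lambda/n$ implies $a_{2n}\leq\lambda/(2n)$ when $2n\geq\rho_0$.

Let $h=0$ on $B_{2n}$. Set $\varepsilon=\kappa(2n)^{-2}$ and $\eta=4d\varepsilon\lambda/n$. By (K3), $m_\eta\leq C\lambda^{1/3}/n\leq\lambda/(4n)$ if $\lambda$ is large. For $s\in[0,1]$, let $J_s$ equal $\beta_c-s\varepsilon$ on the edges of $B_n$ and $\beta_c$ elsewhere. Let $m_s$ and $T_s$ refer to the couplings $J_s$ and the field $h+s\eta\ind_{B_n}$. On $B_n$, subadditivity gives $m_s\leq a_n+m_\eta\leq2\lambda/n$. Hence, by \eqref{eq:ghs},
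\[
\frac{d}{ds}m_s(0)\geq\sum_{u\in B_n}T_s(0,u)\Big(\eta-2d\varepsilon\,\frac{2\lambda}{n}\Big)=0 .
\]
Using subadditivity again, and Lemma \ref{lem:decay} with $\rho=2n$, we get
\[
m_h(0)\leq m_{J_1,h}(0)+m_\eta(0)\leq\frac{a_n}8+\frac{\lambda}{4n}\leq\frac{\lambda}{2n}.
\]
This proves the first assertion. If $h$ is carried by $B_\ell$, it gives $m_h\leq C/\ell$ on $W_{2\ell}$, and \eqref{eq:ball} follows from \eqref{eq:out}.
\findemo

For condition (b), we write $T_{J,h}(x,z)$ as the mass of a measure on connected sets joining $x$ to $z$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:rc}
Consider couplings $J$ and a finite field $h$ in a finite volume $\Lambda$, and write $m,T,G$ for $m_{J,h},T_{J,h},G_J$. There is a random set $\cs\subset\Lambda$ such that, for all $x,y,z\in\Lambda$,
\begin{equation}\label{eq:S}
\begin{gathered}
\P(y\in\cs)=m(y)^2,\qquad \E\big[G^\cs(x,z)\big]=T(x,z),\\
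\E\big[G^\cs(x,z)\ind_{y\in\cs}\big]\leq T(x,z)\,m(y)^2 .
\end{gathered}
\end{equation}
Given $x$ and $z$, there is a measure $\bQ_h$ of mass $T(x,z)$ on the connected sets $\cc\subset\Lambda$ containing $x$ and $z$, with the following properties.
\begin{itemize}
\item[(i)] $\bQ_h[w\in\cc]=\E[G^\cs(x,w)G^\cs(w,z)]$.
\item[(ii)] $\bQ_h[w,w'\in\cc]\leq G(w,w')\big(T(x,w)G(w',z)+T(x,w')G(w,z)\big)$.
\item[(iii)] Let $h'$ be a finite field. Fix a set $\cc$, and let $\nu$ be a function on the edges contained in $\cc$, with $0\leq\nu\leq J$. Set
\[
D_s(u,v)=\av{\sigma_u\sigma_v}_{J-s\nu,\,h+h'}-\av{\sigma_u\sigma_v}_{J-s\nu,\,h}.
\]
Then
\[
\bQ_{h+h'}(\{\cc\})\leq\bQ_h(\{\cc\})\,\exp\Big(-2\int_0^1\sum_e\nu_eD_s(e)\,ds\Big).
\]
\end{itemize}
\end{lemma}

We first show that $\cc$ has many well separated points in $W_r$. Given $r$ and $M$, let $\cc^*$ be the set of $w\in\cc\cap W_r$ such that
\begin{equation}\label{eq:good}
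\sum_{w'\in\cc\cap W_r}\big(g(w-w')+r^{-2}\big)\leq M .
\end{equation}
Observe that $|\cc^*|\leq Mr^2$.

\begin{lemma}\label{lem:good}
There are integers $\kappa_0\geq16$ and $M$, depending only on $d$, with the following property. Let $h$ be a finite field carried by $B_\ell$, and let $x\in B_\ell$, $r\geq\kappa_0\ell$ and $|z|\geq4r$. For the critical model in any large enough volume $\Lambda$,
\begin{equation}\label{eq:many}
\bQ_h\big[|\cc^*|\big]\geq c\,g(z)\sum_{w\in W_r}T_h(x,w).
\end{equation}
Moreover, in infinite volume, we have the Harnack inequality
\begin{equation}\label{eq:har}
\frac{m_h(y)}{g(y)}\asymp\frac{m_h(y')}{g(y')}\quad\text{for }|y|,|y'|\geq4\kappa_0\ell .
\end{equation}
\end{lemma}

\noindent\textbf{Proof.}
Let $w\in W_r$. In Lemma \ref{lem:rc}(i), bound $G^\cs(w,z)$ from below by \eqref{eq:del2}, applied with radius $4\ell$. By \eqref{eq:S} and \eqref{eq:ball},
\[
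\bQ_h[w\in\cc]\geq T_h(x,w)\big(G(w,z)-C\,\mathcal E(w,z)\big),
\]
where $G$ is the two-point function in $\Lambda$ and
\[
\mathcal E(w,z)=\ell^{d-2}g(w)g(z)+\ell^{2\alpha}\sum_{|y|>8\ell}g(w-y)\,g(y)^2\,g(y-z).
\]
For every $y$, including $y=0$, we have
\[
g(w-y)g(y-z)\leq Cg(w-z)\big(g(w-y)+g(z-y)\big).
\]
Since $d>4$, we also have $\sum_{|y|>8\ell}g(y)^2g(v-y)\leq C\ell^{4-d}g(v)$ for $|v|\geq\ell$. It follows that
\begin{equation}\label{eq:err}
\mathcal E(w,z)\leq C\ell^{d-2}\big(g(w)+g(z)\big)g(w-z)\leq C\kappa_0^{2-d}\,g(w-z).
\end{equation}
Note that $g(w-z)\asymp g(z)$, and set $\Sigma=g(z)\sum_{W_r}T_h(x,w)$. If $\kappa_0$ and $\Lambda$ are large, (K1) yields $\bQ_h[|\cc\cap W_r|]\geq c\Sigma$. On the other hand, Lemma \ref{lem:rc}(ii) gives
\[
\bQ_h\big[|\cc\cap W_r|-|\cc^*|\big]\leq\frac1M\sum_{w,w'\in W_r}\big(g(w-w')+r^{-2}\big)\,\bQ_h[w,w'\in\cc]\leq\frac{C\Sigma}M ,
\]
because $\sum g^2<\infty$ and $\sum_{B_{6r}}g\leq Cr^2$. This proves \eqref{eq:many} for a large $M$.

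Since $|\cc^*|\leq Mr^2$, we deduce that $T_h(x,z)\geq cr^{-2}\Sigma$, and this passes to infinite volume. Apply it to the fields $th$ and integrate, using \eqref{eq:int} with $h'=0$. We obtain the converse of \eqref{eq:out}:
\[
m_h(z)\geq c\,g(z)\,r^{-2}\sum_{w\in W_r}m_h(w).
\]
Taking $r=\kappa_0\ell$ in both inequalities gives \eqref{eq:har}.
\findemo

We come to the screening inequality. It is a quantitative form of the GHS inequality; for constant fields, an inequality of this kind is the main tool of \cite{AF}. The mechanism is the following. The field $h'$ raises the edge correlations by an amount of order $m_{h'}^2$, and by Lemma \ref{lem:rc}(iii) this penalizes the set $\cc$ at each of its well separated points. The first step requires the magnetization to dominate the fluctuations at scale $\ell$. This is Ginzburg's criterion, and it accounts for the threshold $\ell^{(d-2)/2}$.

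\begin{proposition}\label{prop:screen}
There is a constant $C_0$ with the following property. Let $h$ and $h'$ be finite fields carried by $B_\ell$, let $|z|\geq C_0\ell$, and write $F(k)=m_k(z)/g(z)$ for any field $k$. If $F(h')\geq C_0\ell^{(d-2)/2}$ and $F(h')\geq C_0F(h)$, then
\[
F(h+h')\leq F(h')+\Big(1-\frac{F(h')^2}{C_0\ell^{2\alpha}}\Big)F(h).
\]
\end{proposition}

\noindent\textbf{Proof.}
We shall choose a large integer $R$, then a small $\varepsilon>0$, and then a large $C_0\geq64\kappa_0$. The constants $c$ and $C$ never depend on $C_0$. Until $R$ and $\varepsilon$ are fixed, they do not depend on these either, while $c_R$ and $C_R$ may depend on $R$.

Set $r=16\kappa_0\ell$ and $a=F(h')r^{2-d}$. We have $F(h')\leq F(h+h')\leq2F(h')$, so \eqref{eq:har} gives
\begin{equation}\label{eq:a}
\begin{gathered}
m_{h+h'}(y)\leq Ca\quad\text{and}\quad m_h(y)\leq Ca/C_0\quad\text{for }|y|\geq r/4,\\
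m_{h+h'}(y)\geq c_1a\quad\text{for }r/4\leq|y|\leq4r,
\end{gathered}
\end{equation}
where $c_1$ depends only on $d$. By the assumption on $F(h')$ and by \eqref{eq:ball},
\begin{equation}\label{eq:gin}
c\,C_0^2\,r^{2-d}\leq a^2\leq Cr^{-2}.
\end{equation}
In particular $r^{d-4}\geq cC_0^2$, so we may assume that $r\geq2R$.

\textbf{First step.} We work in infinite volume. Let $\cc$ be a finite connected set containing $z$. For each $w\in\cc^*$, choose a self-avoiding path $\gamma_w$ in $\cc\cap(w+B_R)$ from $w$ to a point $\bar w$ with $|w-\bar w|=R$. This is possible because $|z-w|\geq r$. All these paths lie in $\{r/2\leq|y|\leq4r\}$. Set
\[
\nu_e=\varepsilon\,\#\{w\in\cc^*;\ e\in\gamma_w\},\qquad J_s=\beta_c-s\nu\quad(0\leq s\leq1).
\]
We take $\varepsilon|B_R|\leq\beta_c/2$, so that $J_s\geq\beta_c/2$. Define $D_s$ as in Lemma \ref{lem:rc}(iii). We shall prove that
\begin{equation}\label{eq:gain}
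\sum_e\nu_eD_s(e)\geq c\,a^2\,|\cc^*| .
\end{equation}

Fix $w\in\cc^*$ and $u\in\{w,\bar w\}$. By \eqref{eq:lower}, \eqref{eq:a} and \eqref{eq:good},
\[
m_{h+h'}(u)-m_{J_s,h+h'}(u)\leq C_R\,\varepsilon a\sum_{w'\in\cc^*}g(w-w')\leq C_RM\varepsilon a .
\]
We take $\varepsilon$ so small that $m_{J_s,h+h'}(u)\geq c_1a/2$. Next, apply \eqref{eq:del2} with radius $r/8$ to the random set $\cs$ associated with $J_s$ and $h+h'$. Using \eqref{eq:S} and \eqref{eq:a}, and letting the volume grow, we get
\begin{align*}
G_{J_s}(w,\bar w)-T_{J_s,h+h'}(w,\bar w)
&\leq Cr^{2-d}+Ca^2\,g*g(w-\bar w)\\
&\leq Ca^2\big(C_0^{-2}+R^{4-d}\big),
\end{align*}
where we used \eqref{eq:gin} in the last line. Now write each of the two terms of $D_s(w,\bar w)$ as $m(w)m(\bar w)+T(w,\bar w)$. Since $T_{J_s,h}\leq G_{J_s}$ and $m_{J_s,h}\leq m_h$, we obtain
\[
D_s(w,\bar w)\geq\frac{c_1^2a^2}4-Ca^2\big(C_0^{-2}+R^{4-d}\big)\geq\frac{c_1^2a^2}8 ,
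\]
provided $R$ and $C_0$ are large. This fixes $R$ and $\varepsilon$.

We pass from the pair $(w,\bar w)$ to edges, following an idea of Lebowitz \cite{Le}. Let $w=x_0,\dots,x_k=\bar w$ be the sites of $\gamma_w$, and set
\[
p_i=\av{\sigma_w\sigma_{x_i}}_{J_s,h+h'},\qquad q_i=\av{\sigma_w\sigma_{x_i}}_{J_s,h}.
\]
By Griffiths' inequality, $q_i\geq\tanh(\beta_c/2)^{|B_R|}$. So \eqref{eq:leb} gives
\[
D_s(x_i,x_{i+1})\geq|p_{i+1}q_i-p_iq_{i+1}|\geq c_R\Big|\frac{p_{i+1}}{q_{i+1}}-\frac{p_i}{q_i}\Big| .
\]
As $p_0=q_0=1$ and $q_k\leq1$, we conclude that
\[
\sum_{e\in\gamma_w}D_s(e)\geq c_R\Big(\frac{p_k}{q_k}-1\Big)\geq c_RD_s(w,\bar w).
\]
Summing over $w\in\cc^*$ proves \eqref{eq:gain}.

\textbf{Second step.} The pair $(\cc^*,\nu)$ takes only finitely many values. Hence \eqref{eq:gain}, integrated in $s$ and with $c$ halved, holds for all $\cc$ at once in any large enough volume $\Lambda$. By \eqref{eq:gin}, $a^2|\cc^*|\leq Ma^2r^2\leq C$. For $x\in B_\ell$, Lemma \ref{lem:rc}(iii) and \eqref{eq:many} then give
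\[
T_h(x,z)-T_{h+h'}(x,z)\geq\bQ_h\big[1-e^{-ca^2|\cc^*|}\big]\geq c\,a^2g(z)\sum_{w\in W_r}T_h(x,w).
\]
The inequality between the outer terms passes to infinite volume. It holds with $th$ in place of $h$ for every $t\in[0,1]$, since $F(th)\leq F(h)$. Multiply it by $h(x)$, sum over $x$ and integrate in $t$. By \eqref{eq:int} and \eqref{eq:out},
\[
m_h(z)+m_{h'}(z)-m_{h+h'}(z)\geq c\,a^2g(z)\sum_{w\in W_r}m_h(w)\geq c\,a^2r^2\,m_h(z).
\]
Since $a^2r^2\asymp F(h')^2\ell^{-2\alpha}$, the proposition holds for $C_0$ large enough.
\findemo

Let $h$ be a finite-valued field, and set $\sm(A)=m_{h\ind_A}(0)$ for finite $A$. This function is nondecreasing and subadditive, and
\[
\sm(\{x\})=\tanh(h(x))\,G(0,x)\leq C\,(h(x)\wedge1)\,g(x).
\]
After a translation, conditions (a) and (b) of Proposition \ref{prop:crit} are \eqref{eq:ball} and Proposition \ref{prop:screen}. We obtain
\begin{equation}\label{eq:upper}
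m_h(0)\leq C\capa(h\wedge1).
\end{equation}
By increasing limits, this holds for every field.

\section{Lower bound for the magnetization and proof of Theorem \ref{th:main}}

Let $\mu$ be a measure. By \eqref{eq:S}, \eqref{eq:del}, (K1) and the bound $m_\mu\leq Cg*\mu$, we have for $t\in[0,1]$
\[
T_{t\mu}(0,x)\geq c\,g(x)-C\sum_yg(y)\,\big(g*\mu(y)\big)^2\,g(y-x).
\]
Therefore \eqref{eq:int} gives
\begin{equation}\label{eq:third}
m_\mu(0)\geq c\,(\mu,g)-C\,I(\mu).
\end{equation}
If $\mu\leq h$ and $I(\mu)\leq(\mu,g)$, we apply this to $\varepsilon\mu$ for a small constant $\varepsilon$. We get $m_h(0)\geq(c\varepsilon-C\varepsilon^3)(\mu,g)$, and so $m_h(0)\geq c\capa(h)$. Together with \eqref{eq:upper}, this shows that
\begin{equation}\label{eq:both}
m_h(0)\asymp\capa(h)\asymp\capa(h\wedge1).
\end{equation}

It remains to prove the same estimate for the Landau equation. Bounded subsolutions and supersolutions of \eqref{eq:landau} satisfy the comparison principle, as one sees at points where their difference is almost maximal. Hence $u_h$ exists, is unique, and takes values in $[0,1]$. It is nondecreasing and subadditive in $h$, and continuous along increasing sequences of fields.

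\begin{lemma}\label{lem:landau}
For every $f:\Z^d\to[0,1]$, we have $u_f(0)\asymp\capa(f)$.
\end{lemma}

\noindent\textbf{Proof.}
Let $\Gamma\asymp g$ be the Green function of $-\Delta$. For a measure $\mu\leq1$, we have $u_\mu\leq\Gamma*\mu$ and $u_\mu=\Gamma*\mu-\Gamma*u_\mu^3$. So \eqref{eq:third} holds for $u_\mu$, and the lower bound follows as above.

For the upper bound, we apply Proposition \ref{prop:crit} to $\sm(A)=u_{f\ind_A}(0)$. The condition on singletons follows from $u_\mu\leq\Gamma*\mu$. After a translation, we may take $A,A'\subset B_\ell$ and evaluate at a point $z$. Set $u=u_{f\ind_A}$, $u'=u_{f\ind_{A'}}$ and $u''=u_{f\ind_{A\cup A'}}$.

The functions $y\mapsto2/(2+(\pm y_i-\ell)_+)$ are supersolutions, so $u\leq2/\ell$ when $|y|\geq2\ell$. Outside $B_\ell$, the function $u$ is subharmonic and tends to $0$. The maximum principle gives $u\leq C\ell^\alpha g$ for $|y|\geq2\ell$, which is (a).

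Let $r=\kappa_1\ell$, with $\kappa_1$ a large integer, and let $|z|\geq4r$. On $\{r/2\leq|y|\leq4r\}$, the function $u$ solves a linear Schr\"odinger equation with potential $u^2\leq Cr^{-2}$. It therefore satisfies Harnack's inequality on $W_r$. (It is comparable there to its average on $\{3r/4\leq|y|\leq7r/2\}$: from above by subharmonicity, and from below by the Feynman--Kac formula at time $r^2$.) Using the maximum principle outside $B_r$, we deduce that on $W_r$,
\[
u\geq c\,r^{2-d}F(A),\quad\text{and likewise}\quad u'\geq c\,r^{2-d}F(A').
\]
The function $v=u+u'-u''$ is nonnegative and satisfies
\[
(-\Delta+V)v=(u+u')^3-u^3-u'^3\geq3uu'^2,
\]
where $V=(u+u')^2+(u+u')u''+u''^2$. Outside $B_{8\ell}$ we have $V\leq C\ell^{2\alpha}g^2$. Let $\Gamma_V$ be the Green function of $-\Delta+V$. Discard the walks which visit $B_{8\ell}$, and use the resolvent identity for the others. By the computation leading to \eqref{eq:err}, for $w\in W_r$ and $\kappa_1$ large,
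\[
\Gamma_V(w,z)\geq\Gamma(w-z)-C\,\mathcal E(w,z)\geq c\,g(z).
\]
Thus
\[
v(z)\geq3\sum_{w\in W_r}\Gamma_V(w,z)\,u(w)\,u'(w)^2\geq c\,g(z)\,F(A)F(A')^2\,\ell^{-2\alpha},
\]
which is (b).
\findemo

\noindent\textbf{Proof} of Theorem \ref{th:main}.
The first assertion is contained in \eqref{eq:both}. Since $u_h=u_{h\wedge1}$, the second follows at $x=0$ from \eqref{eq:both} and Lemma \ref{lem:landau}. It follows at any other site by translating the field.
\findemo

\section{Plus boundary conditions and maximal solutions}

We first prove the two corollaries, and then compute the magnetization near a flat defect. Observe that
\[
\Capa(A)=\sup\big\{|\mu|;\ \mu\text{ carried by }A,\ \|g*\mu\|_3^3\leq|\mu|\big\}.
\]

\noindent\textbf{Proof} of Corollary \ref{cor:wiener}.
The first comparison is Theorem \ref{th:main}. Apply Lemma \ref{lem:sum} to optimal measures for finitely many of the sets $A_n$, with $\ell_n=2^n$. This shows that the series is at most $C\capa(A)$.

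Conversely, $m_A(0)\leq\sum_nm_{A_n}(0)\leq C\sum_n\capa(A_n)$. Let $\mu$ be carried by $A_n$, with $I(\mu)\leq(\mu,g)$. Then
\[
c\,|\mu|^3\,2^{-2n\alpha}\leq\sum_{|y|\leq2^{n+2}}\big(g*\mu(y)\big)^3\leq C\,2^{n(d-2)}I(\mu)\leq C|\mu| .
\]
The sum over $|y|>2^{n+2}$ is at most $C|\mu|^32^{-2n\alpha}$. Hence $\|g*\mu\|_3^3\leq C|\mu|$, and so $|\mu|\leq C\Capa(A_n)$. This gives $\capa(A_n)\leq C2^{-n(d-2)}\Capa(A_n)$.
\findemo

\noindent\textbf{Proof} of Corollary \ref{cor:pde}.
For a compact set $H\subset\R^d$, let
\[
\mathbf C(H)=\bigg[\inf_\nu\int_{\R^d}\Big(\int|x-y|^{2-d}\,\nu(dx)\Big)^3dy\bigg]^{-1/2},
\]
where $\nu$ runs over the Borel probability measures on $H$. This Riesz capacity is homogeneous of degree $\alpha$, and it is comparable to $C_{2,3/2}$ on the subsets of a fixed ball \cite{AH}. Let $K^j$ be the part of $K$ where the Euclidean norm lies in $[2^j,2^{j+1}]$. The estimate of Marcus and V\'eron \cite{MV} for maximal solutions reads, for $q=3$,
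\begin{equation}\label{eq:mv}
U_K(0)\asymp\sum_{j\in\Z}2^{-j}C_{2,3/2}(2^{-j}K^j)\asymp\sum_{j\in\Z}2^{-j(d-2)}\,\mathbf C(K^j).
\end{equation}

We claim that, for every compact set $H$,
\begin{equation}\label{eq:disc}
c\,\mathbf C(H)\leq\liminf_{N\to\infty}\frac{\Capa(H_N)}{N^\alpha}\leq\limsup_{N\to\infty}\frac{\Capa(H_N)}{N^\alpha}\leq C\,\mathbf C(H).
\end{equation}
Indeed, let $\nu_N$ be the image under $x\mapsto\lfloor Nx\rfloor$ of a probability measure $\nu$ on $H$. For $y'\in y+[0,1)^d$, we have $g*\nu_N(y)\leq C\int|y'-Nx|^{2-d}\nu(dx)$. This gives the first inequality. Conversely, let $\nu_N$ be optimal for $H_N$. Along a subsequence achieving the upper limit, the images of $\nu_N$ under $x\mapsto x/N$ converge weakly to a probability measure $\nu$ on $H$. Then
\[
\liminf N^{d-2}\,g*\nu_N(\lfloor Ny\rfloor)\geq\int|x-y|^{2-d}\nu(dx),
\]
and Fatou's lemma gives the last inequality in \eqref{eq:disc}.

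Only finitely many $K^j$ are nonempty, and $K_N=\bigcup_j(K^j)_N$. For $N$ large, $(K^j)_N$ meets the shell of index $n$ only if $2^n\asymp2^jN$. Moreover, for a union of a bounded number of sets, $\Capa$ is comparable to the sum of the capacities of the sets: use monotonicity, and restrict a measure to the set of largest mass. So Corollary \ref{cor:wiener} gives, for $N$ large,
\[
N\,m_{K_N}(0)\asymp\sum_j2^{-j(d-2)}N^{-\alpha}\Capa\big((K^j)_N\big).
\]
Both assertions now follow from \eqref{eq:mv} and \eqref{eq:disc}.
\findemo

\begin{corollary}
Let $1\leq k\leq d-1$ and $A=\Z^k\times\{0\}^{d-k}$. If $x$ is at distance $r\geq2$ from $A$, then
\[
m_A(x)\asymp
\begin{cases}
r^{-1}&\text{if }d-k\leq2,\\
r^{-1}(\log r)^{-1/2}&\text{if }d-k=3,\\
r^{2-(d-k)}&\text{if }d-k\geq4 .
\end{cases}
\]
\end{corollary}

\noindent\textbf{Proof.}
Let $\nu$ be a probability measure on a $k$-dimensional box of side $R\geq2$. At most $C(R/\ell)^k$ cubes of side $\ell\leq R$ meet the box. Hence $\sum_{\ell_Q=\ell}\nu(Q)^3\geq c(\ell/R)^{2k}$, and the uniform measure satisfies the reverse bound up to a constant. By Lemma \ref{lem:wolff} with $b=2$, the capacity of the box is comparable to
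\[
R^k\Big(\sum_{1\leq 2^n\leq R}2^{2n(k-\alpha)}\Big)^{-1/2}.
\]
This is of order $R^\alpha$ if $k>\alpha$, of order $R^\alpha(\log R)^{-1/2}$ if $k=\alpha$, and of order $R^k$ if $k<\alpha$.

The set $(A-x)_n$ is empty if $2^{n+1}\leq r$. It is always contained in a $k$-dimensional box of side $C2^n$, and it contains one of side $c2^n$ if $2^n\geq4r$. It remains to sum the series of Corollary \ref{cor:wiener}.
\findemo

\section{Appendix}

We prove Lemma \ref{lem:rc} with the random current representation \cite{GHS,Ai}, which we first recall.

\subsection{Random currents}

Add to $\Lambda$ a vertex $\gh$, joined to each site $x$ by an edge of coupling $h(x)$, and set $\sigma_\gh=1$. A current $n$ assigns a nonnegative integer $n_e$ to each edge. Its weight is $\omega(n)=\prod_eJ_e^{n_e}/n_e!$. Its set of sources $\partial n$ consists of the vertices $u$ for which $\sum_{e\ni u}n_e$ is odd. Up to a factor $2^{|\Lambda|}$, the partition function is $Z_{J,h}(\Lambda)=\sum_{\partial n=\emptyset}\omega(n)$.

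Write $xy$ for the symmetric difference of $\{x\}$ and $\{y\}$. Let $\bM^{xy,uv}$ be the measure which gives mass $\omega(n_1)\omega(n_2)/Z_{J,h}(\Lambda)^2$ to each pair of currents with $\partial n_1=xy$ and $\partial n_2=uv$. Its total mass is $\av{\sigma_x\sigma_y}\av{\sigma_u\sigma_v}$. In particular $\P=\bM^{\emptyset,\emptyset}$ is a probability measure. Connections and clusters refer to the edges where $n_1+n_2>0$. The switching lemma states that, for every event $\mathcal A$ depending only on $n_1+n_2$,
\begin{equation}\label{eq:sw}
\bM^{xw,wz}[\mathcal A]=\bM^{xz,\emptyset}[\mathcal A,\ w\leftrightarrow z].
\end{equation}

We shall also condition on clusters. If the cluster of a given vertex has a prescribed vertex set, then both currents vanish on the edges leaving this set. The sum over currents then factorizes into a sum inside the set and a sum on its complement, and the latter is constrained only by the sources.

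\subsection{Proof of Lemma \ref{lem:rc}}

Let $\cs$ be the set of sites connected to $\gh$. Let $\bQ_h$ be the distribution of the cluster $\cc$ of $x$ under $\bM^{xz,\emptyset}$, restricted to the event $x\not\leftrightarrow\gh$. The set $\cc$ contains $z$ by parity.

\textbf{First step.} By \eqref{eq:sw} with $w=\gh$, we have $\bM^{xz,\emptyset}[x\leftrightarrow\gh]=m(x)m(z)$. So $\P(y\in\cs)=m(y)^2$, and $\bQ_h$ has mass $T(x,z)$. Conditioning on $\cs$ shows that
\begin{equation}\label{eq:condS}
\bQ_h[\,\cdot\,]=\E\big[\bM^{xz,\emptyset}_{\Lambda\setminus\cs}[\cc\in\cdot\,]\big],
\end{equation}
where the inner measure is that of the zero-field model on $\Lambda\setminus\cs$, and is $0$ if $x$ or $z$ lies in $\cs$. In particular $T(x,z)=\E[G^\cs(x,z)]$. Conditioning first on $\cs$ and then on $\cc$, we also get
\[
\E\big[G^\cs(x,z)\ind_{y\in\cs}\big]=\bM^{xz,\emptyset}[x\not\leftrightarrow\gh,\ y\leftrightarrow\gh]=\bQ_h\big[m^\cc(y)^2\big].
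\]
Here $m^\cc\leq m$ is the magnetization after $\cc$ has been deleted. This proves \eqref{eq:S}.

\textbf{Second step.} Consider a zero-field model with two-point function $G$. By \eqref{eq:sw},
\begin{equation}\label{eq:one}
\bM^{xz,\emptyset}[w\in\cc]=G(x,w)G(w,z).
\end{equation}
With \eqref{eq:condS}, this gives (i). The corresponding bound for two points is in \cite{ADC}, and we recall why it holds. Let $\cc'$ be the cluster of $w'$. By \eqref{eq:sw} and conditioning on $\cc'$,
\[
\bM^{xz,\emptyset}[w,w'\in\cc]=G(x,w)G(w,z)-\E\big[G^{\cc'}(x,w)G^{\cc'}(w,z)\big].
\]
Since $G^{\cc'}\leq G$, the right-hand side is at most
\[
\E\big[(G-G^{\cc'})(x,w)\big]\,G(w,z)+G(x,w)\,\E\big[(G-G^{\cc'})(w,z)\big].
\]
Conditioning on $\cc'$ in \eqref{eq:one} gives $\E[(G-G^{\cc'})(u,v)]=G(u,w')G(w',v)$. Hence
\[
\bM^{xz,\emptyset}[w,w'\in\cc]\leq G(x,w')G(w',w)G(w,z)+G(x,w)G(w,w')G(w',z).
\]
Apply this on $\Lambda\setminus\cs$. In each term, bound the last two factors by their values on $\Lambda$. Then \eqref{eq:condS} and \eqref{eq:S} give (ii).

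\textbf{Third step.} The edges between $\cc$ and $\gh$ carry no current. Hence
\[
\bQ_h(\{\cc\})=\pi(\cc)\,\Big(\frac{Z_{J,h}(\Lambda\setminus\cc)}{Z_{J,h}(\Lambda)}\Big)^2,
\]
where $\pi(\cc)$ does not depend on the field. For $\Lambda'\subset\Lambda$ and couplings $J'$, set
\[
\psi(J',\Lambda')=\log\frac{Z_{J',h+h'}(\Lambda')}{Z_{J',h}(\Lambda')}=\int_0^1\sum_{y\in\Lambda'}h'(y)\,\av{\sigma_y}_{\Lambda',J',h+th'}\,dt .
\]
Then
\[
\bQ_{h+h'}(\{\cc\})=\bQ_h(\{\cc\})\,\exp\big(-2\psi(J,\Lambda)+2\psi(J,\Lambda\setminus\cc)\big).
\]
By Griffiths' inequality, $\psi$ is nondecreasing in the volume. Since $\nu$ vanishes on the edges of $\Lambda\setminus\cc$, we have
\[
\psi(J,\Lambda\setminus\cc)=\psi(J-\nu,\Lambda\setminus\cc)\leq\psi(J-\nu,\Lambda).
\]
Finally, differentiating the logarithm of the partition function in the couplings gives
\[
\psi(J,\Lambda)-\psi(J-\nu,\Lambda)=\int_0^1\sum_e\nu_eD_s(e)\,ds .
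\]
This proves (iii).
\findemo

\end{document}
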